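\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\swrz}{\mathcal{S}}
\newcommand{\cs}{\mathfrak{c}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bs}{\backslash}
\newcommand{\triv}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ai}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\h}{\mathbf{h}}
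\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The cubic Shimura lift and the Bernstein center]{On the cubic Shimura lift to PGL(3):\\ smooth transfer and the Bernstein center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a nonarchimedean local field of characteristic not $2$ or $3$ that contains the cube roots of unity; the residual characteristic is arbitrary. We compare the relative orbital integrals on $\PGL_3(F)$ attached to the minimal representation of $\SO_8$ with the Kuznetsov orbital integrals on the cubic cover of $\SL_3(F)$. We show that every test function on either side has a transfer to the other, and that the transfer is equivariant for a unique homomorphism between the Bernstein centers. This extends the Fundamental Lemma of Friedberg and Offen from the spherical Hecke algebra to all Bernstein components, and it gives a local cubic Shimura lift for all generic representations. We also prove the spherical Fundamental Lemma in residual characteristic $2$, the one remaining case in which it can be formulated.
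\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we match orbital integrals on $G=\PGL_3(F)$ and on the cubic cover $G'$ of $\SL_3(F)$ for all test functions, compatibly with the action of the whole Bernstein center. Here $F$ is a nonarchimedean local field of characteristic not $2$ or $3$ containing the cube roots of unity. Finite extensions of $\mathbb Q_2$ and $\mathbb Q_3$ are allowed.

The comparison comes from the cubic Shimura correspondence. In rank one the correspondence was constructed by Ginzburg, Rallis and Soudry \cite{GRS}, and Mao and Rallis \cite{MR} recovered it from a relative trace formula. In rank two, Bump, Friedberg and Ginzburg \cite{BFG} predicted that lifts to $\PGL_3$ are detected by a period against the minimal representation of $\SO_8$. Friedberg and Offen set up the corresponding relative trace formula. In residual characteristic greater than $3$ they proved its Fundamental Lemma, first for the unit elements \cite{FO1} and then for the spherical Hecke algebras \cite{FO2}. These are the only earlier matching results for this comparison that we know of. A theory of germs for it is proposed as a problem in \cite[\S3]{FO2}.

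The main theorem of \cite{FO2} says that one pair of test functions matches, and continues to match after a spherical Hecke operator is applied. We prove that every test function belongs to a matching pair, and that every matching pair continues to match after an element of the Bernstein center is applied. For endoscopic transfer a statement of this kind is a conjecture of Haines \cite{Ha}; see \cite{Li} for the case of base change on principal series blocks. In our setting there is no map between the Bernstein centers to begin with. It is produced by the proof.

The existence of the transfer is proved locally. We express both families of orbital integrals through Airy integrals in one variable. This determines their germs, in the sense used by Jacquet and Ye \cite{JY} for the linear group $\GL_3$.

For the Bernstein center we use the global trace formula, with the theorem of \cite{FO2} as input at almost all places. The obstacle is that $G'$ does not have unique Whittaker models. Separating Hecke eigenvalues isolates only one combination of Bessel distributions for each near equivalence class, and the local components within a class are not known to be related. We use instead the fact that these combinations are \emph{positive}. The Kuznetsov orbital integrals form a noncommutative algebra $\B$ with a trace, on which the Bernstein center of $G$ acts through the transfer. We show that this action has many positive eigenfunctionals, respects the inner product, and has a certain finiteness property. An argument modeled on Kadison's inequality and Choi's multiplicative domains \cite{Ch} then forces it to be multiplication by central elements.

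We do not treat $F=\C$ in full. There we transfer only the functions supported away from the most singular fiber, which is all that the global argument needs.

The contents are as follows. Section~\ref{s:not} fixes notation and Section~\ref{s:main} states the main result, Theorem~\ref{thm main}. Sections~\ref{s:rel} and~\ref{s:met} give formulas for the relative and the metaplectic orbital integrals, which are compared in Section~\ref{s:transfer}. The algebra $\B$ is studied in Section~\ref{s:alg}, and its positive eigenfunctionals are constructed in Section~\ref{s:global}. Section~\ref{s:two} evaluates the unit elements in residual characteristic $2$. The proof is completed in Section~\ref{s:proof}.

\section{The groups and the orbital integrals}\label{s:not}

\subsection{Notation}
We follow \cite{FO2}. Let $F$ be as above, with ring of integers $\O$, maximal ideal $\p=\varpi\O$, and residue field of size $q$ and characteristic $p$. Let $\mu_3=\langle\rho\rangle\subset F$, identified with $\mu_3(\C)$, and let $(\cdot,\cdot)$ be the cubic Hilbert symbol. Note that $-1$ is a cube and $-3$ is a square. Let $\psi$ be an additive character of conductor $\O$, and give $F$ the self-dual measure. In Sections~\ref{s:rel}--\ref{s:transfer} the conductor may be arbitrary. When we allow $F=\C$, the symbol is trivial and $\abs{\cdot}$ is the module.

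Let $B=TN$ be the upper triangular Borel subgroup of $G$, with modulus $\delta$. Let $B^-$ be the lower triangular subgroup of $G$ or of $\SL_3(F)$. For $u\in N$ write $x=u_{12}$, $y=u_{23}$, $z=u_{13}$ and $\theta(u)=\psi(x+y)$. The matrix units are $E_{ij}$. In $\SL_2(F)$ let $N_2=\{n(t)=\sm1t01\}$, the stabilizer of $e_2=(0,1)$, and let $\SL_2(\O)$ have volume one.

\subsection{The relative orbital integrals}
Let $\omega$ be the Weil representation of $\SL_2(F)\times\SO_8(F)$ on $\swrz(F^8)$, restricted to $\SL_2(F)\times G$ through the adjoint representation as in \cite[\S\S3--4]{FO1}. Write $\xi=(\xi_1,\dots,\xi_4)$ with $\xi_i\in F^2$, and $p_{ij}=\xi_{i,1}\xi_{j,2}-\xi_{i,2}\xi_{j,1}$. For $h=(g,u)$ in $H=\SL_2(F)\times N$ we have $\omega(h)\phi(\xi)=\cs(\xi,h)\phi(\xi\cdot h)$, where
\begin{align*}
\xi\cdot h&=\bigl(\xi_1,\ \xi_2+x\xi_1,\ \xi_3-y\xi_1,\ \xi_4+x\xi_3+\rho^2y\xi_2-(xy+\rho z)\xi_1\bigr)g,\\
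\cs(\xi,h)&=\psi\bigl(2[\rho^2y(z-xy)p_{12}+\rho xzp_{13}-(xy+\rho^2z)p_{14}\\
&\hspace{4.5cm}-(\rho^2xy+z)p_{23}+\rho yp_{24}+xp_{34}]\bigr).
\end{align*}
For $t\in T$ we have $\omega(t)\phi(\xi)=\delta(t)\phi(\frac{t_1}{t_3}\xi_1,\frac{t_2}{t_3}\xi_2,\frac{t_1}{t_2}\xi_3,\xi_4)$. The point $\xi$ is relevant if $\cs(\xi,\cdot)\theta$ is trivial on its stabilizer $H_\xi$, and then
\[
\O(\xi,\phi)=\int_{H_\xi\bs H}\omega(h)\phi(\xi)\theta(h)\,dh,
\]
the integration over $N$ being carried out first. For $a,b\in F^*$ put
\[
\xi(a,b)=(e_2,(a,0),(b,0),0),\qquad \I_\phi(a,b)=\O(\xi(-a/54,b/54),\phi).
\]
Accordingly we regard $F^8$ as fibered over the $(a,b)$-plane by $(54p_{12},-54p_{13})$. By \cite[\S4.2]{FO1} the relevant orbits over the origin are those of
\[
\xi[1]=(0,e_2,\rho^2e_2,0),\quad \xi[2]=(0,e_2,\rho e_2,(\tfrac12\rho^2,0)),\quad \xi[3]=(e_2,0,0,0).
\]
This classification is linear algebra and does not involve $p$.

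\subsection{The metaplectic orbital integrals}
Let $G'=\SL_3(F)\times\mu_3$ be defined by the cocycle $\sigma$ of \cite{BLS}, and let $\s(g)=(g,1)$. The section $\s$ is a homomorphism on $N$ and on the root groups $y_i(r)=1+rE_{i+1,i}$, and it commutes with left and right translation by $N$. If $g\in NtwN$ and $g'\in Nt'w'N$, with $t,t'$ diagonal and $w,w'$ permutations whose lengths add, then
\begin{equation}\label{eq cocycle}
\sigma(g,g')=\sigma(t,wt'w^{-1})\sigma(w,t'),\qquad \sigma(t,t')=\prod_{i<j}(t_i,t_j'),\qquad \sigma(s_i,t)=(t_{i+1},t_i),
\end{equation}
where $s_i$ is a simple reflection. Let $\swrz(G')$ be the convolution algebra of smooth, compactly supported, anti-genuine functions, with involution $f^*(g)=\overline{f(g^{-1})}$ and left regular action $L$. For relevant $\gamma$ put
\[
\O'(\gamma,f)=\int_{(N\times N)_\gamma\bs N\times N}f(u_1^{-1}\gamma u_2)\theta(u_1^{-1}u_2)\,d(u_1,u_2),
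\]
with the self-dual measure in each root coordinate as in \cite[\S2.7]{FO2}. We fiber $G'$ over the $(a,b)$-plane by $(g_{31},\,g_{21}g_{32}-g_{22}g_{31})$. Up to $\mu_3$, the relevant orbits are those of the three central elements $\s(\zeta I_3)$, $\zeta\in\mu_3$, and of
\[
\gamma(a,b)=\s\begin{pmatrix}&&b^{-1}\\&-a^{-1}b&\\a&&\end{pmatrix},\quad
\gamma_1(r)=\s\begin{pmatrix}&r^{-2}\\ rI_2&\end{pmatrix},\quad
\gamma_2(r)=\s\begin{pmatrix}&rI_2\\ r^{-2}&\end{pmatrix}.
\]
Let $\gamma^*(a,b)$ be the product of $\gamma(a,b)$ with the Hilbert symbol of $a$ and $b$. Put
\[
\J_f(a,b)=\O'(\gamma^*(a,b),f)=(b,a)\,\O'(\gamma(a,b),f),\qquad \tau_\zeta(f)=\O'(\s(\zeta I_3),f),\qquad \tau=\tau_1.
\]
For $t\in T$ let $t'=t^3/\det t\in\SL_3(F)$ and $\iota(t)=\s(t')$. By \eqref{eq cocycle}, $\iota$ is a homomorphism into the center of the preimage $T'$ of the diagonal torus, and
\begin{equation}\label{eq iota}
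\iota(t)\gamma^*(a,b)=\gamma^*(t_3'a,\,b/t_1').
\end{equation}
The image of $\iota$ contains the elements $\s(\zeta I_3)$. Since $\gamma(a,b)^{-1}=\gamma(b,a)$ and $\gamma_1(r)^{-1}=\gamma_2(r^{-1})$, we also have
\begin{equation}\label{eq star}
\J_{f^*}(a,b)=\overline{\J_f(b,a)},\qquad \O'(\gamma_2(r^{-1}),f^*)=\overline{\O'(\gamma_1(r),f)}.
\end{equation}

\section{Statement of the main theorem}\label{s:main}

We say that $\phi\in\swrz(F^8)$ and $f\in\swrz(G')$ \emph{match}, and write $\phi\leftrightarrow f$, if $\I_\phi=\J_f$ on $F^*\times F^*$.

If $p\ne3$, the cover splits over $\SL_3(\O)$. In this case let $\H$ and $\H'$ be the spherical Hecke algebras of $G$ and $G'$, let $f_\circ$ be the unit of $\H'$, and let $\phi_\circ$ be the characteristic function of $(\frac12\O\times\O)^4$. This is the spherical vector of $\omega$. For odd $p$ it is the characteristic function of $\O^8$. We shall use the following result.

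\begin{theorem}[{\cite[Theorem 3.1(1)]{FO2}}]\label{thm FO}
Suppose that $p>3$, and let $\Sh_\circ:\H\to\H'$ be the algebra isomorphism defined in \cite[\S3]{FO2}. Then $\omega(h)\phi_\circ\leftrightarrow\Sh_\circ(h)$ for all $h\in\H$.
\end{theorem}

By \cite[\S5.2.5]{FO2}, $\Sh_\circ$ commutes with the involutions.

Let $\ZZ$ be the Bernstein center of $G$. Bernstein's theory also applies to $G'$ \cite{Be,FP}. Call a genuine representation $\pi'$ of $G'$ \emph{generic} if $\pi'_{N,\theta}\ne0$. Let $\ZZ'$ be the product of the centers of the blocks that contain a generic irreducible representation. It acts on $\swrz(G')$ through $L$. The other blocks contribute nothing to the orbital integrals.

\begin{theorem}\label{thm main}
Let $F$ be a nonarchimedean local field of characteristic not $2$ or $3$ that contains $\mu_3$.
\begin{enumerate}
\item Every $\phi\in\swrz(F^8)$ matches some $f\in\swrz(G')$, and every $f$ matches some $\phi$. The orbital integrals of a matching pair over all the other relevant orbits also agree, up to the transfer factors in Proposition~\ref{prop transfer}.
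\item There is a unique algebra homomorphism $\Sh:\ZZ\to\ZZ'$ such that
\[
\phi\leftrightarrow f\quad\Longrightarrow\quad z\phi\leftrightarrow\Sh(z)f\qquad\text{for all }z\in\ZZ.
\]
\item Let $\chi'$ be an irreducible genuine representation of $T'$, and let $\chi$ be the character by which $T$ acts on it through $\iota$. Then $\Sh(z)$ acts on $\Ind_{T'N}^{G'}\chi'$ by the scalar by which $z$ acts on $\Ind_B^G\chi$ (normalized induction).
\item If $p\ne3$, then $\omega(h)\phi_\circ\leftrightarrow h'$ whenever $h\in\H$ and $h'\in\H'$ have the same eigenvalues on the unramified principal series that correspond in (3).
\end{enumerate}
\end{theorem}

Part (4) is new for $p=2$. For $p=3$ the cover does not split over $\SL_3(\O)$, and parts (2) and (3) take the place of the Fundamental Lemma.

By part (2), each generic irreducible representation $\pi'$ of $G'$ has a \emph{lift}: the unique generic irreducible representation of $G$ on which every $z\in\ZZ$ acts as $\Sh(z)$ does on $\pi'$. For supercuspidal representations this gives a local form of the conjecture of \cite{BFG}, with multiplicities.

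\begin{corollary}\label{cor mult}
Let $\pi$ be an irreducible supercuspidal representation of $G$. Then
\[
\dim\Hom_{\SL_2(F)\times G}(\omega,\triv\boxtimes\pi)=\sum_{\pi'}\bigl(\dim\pi'_{N,\theta}\bigr)^2\quad\text{in }\mathbb Z_{\ge0}\cup\{\infty\},
\]
where $\pi'$ runs over the generic irreducible representations that lift to $\pi$. In particular, $\pi$ is a lift if and only if the left hand side is non-zero.
\end{corollary}

\section{Formulas for the relative orbital integrals}\label{s:rel}

\subsection{Airy integrals}
For $\zeta\in\mu_3$ and $\Phi\in C_c^\infty(F^3)$ define
\[
\Ai_\zeta\Phi(a,b)=\abs{ab}^{-1}\int_F\Phi(a,b,c)\,\psi\Bigl(\frac{3(a+\zeta b)c-c^3}{ab}\Bigr)\,dc,\qquad A_\zeta=\Ai_\zeta\triv_{\O^3}.
\]
The substitution $(a,b,c)\mapsto(-54a,54b,-18c)$ turns the phase into
\begin{equation}\label{eq relphase}
\frac{(\zeta b-a)c-2c^3}{ab}.
\end{equation}

\begin{lemma}\label{lem airy}
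The germ of $\Ai_\zeta\Phi$ at the origin is $\Phi(0)A_\zeta$, and the three germs $A_\zeta$ are linearly independent. For $a_0\ne0$, the germ of $\Ai_1\Phi$ at $(a_0,0)$ determines, and is determined by, the values $\Phi(a_0,0,r)$ with $r^2=a_0$. The same holds with $a$ and $b$ interchanged.
\end{lemma}

\begin{proof}
A compact open set of non-zero $c$ contributes nothing when $a,b$ are small, because the phase is not stationary there. For $a$ near $a_0$ and $b$ small, stationary phase gives
\[
\Ai_\zeta\Phi(a,b)=\abs{ab}^{-1}\sum_{r^2=a}\Phi(a,0,r)\,\psi(3\zeta/r)\,\psi(2r/b)\int_\O\psi\Bigl(\frac{-3u^2}{rb}\Bigr)du.
\]
The last integral is non-zero, and it is unchanged when $b$ is multiplied by the square of a unit. On such a set of small $b$ the functions $\psi(\pm2r/b)$ are independent, so their coefficients can be recovered. Finally, the three functions $\psi(3\zeta/r)$ are independent on every punctured neighborhood of $r=0$.
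\end{proof}

\subsection{The open set $\xi_1\ne0$}
For $u\in N$ put $r=bx$, $s=ay$ and $m=xy+\rho z$. Then
\begin{equation}\label{eq coords}
\begin{split}
\xi(a,b)\cdot u&=\bigl(e_2,(a,x),(b,-y),(r+\rho^2s,-m)\bigr),\\
\cs(\xi(a,b),u)\theta(u)&=\psi(W),\qquad W=x+y+2xy(r-s)-2m(r+\rho s).
\end{split}
\end{equation}
For $a,b,c\in F$ let
\[
\xi(a,b,c)=\bigl(e_2,(a,0),(b,0),((\rho^2-1)c,0)\bigr),\qquad \xi^*(a,b,c)=\xi(-a/54,\,b/54,\,-c/18).
\]

\begin{lemma}\label{lem chart}
Here $F=\C$ is allowed. There is a surjection $\phi\mapsto\Phi$ from $C_c^\infty(\{\xi_1\neq0\})$ to $C_c^\infty(F^3)$, commuting with multiplication by functions of $(a,b)$, such that $\I_\phi=\Ai_1\Phi$. The relevant orbits with $\xi_1\ne0$ and $ab=0$ are represented by the points $\xi^*(a,b,c)$ with $c^2=a+b$, and for these
\[
\Phi(a,b,c)=\abs{162}\,\O(\xi^*(a,b,c),\phi).
\]
\end{lemma}

\begin{proof}
Fix a smooth section $\Sigma\subset\SL_2(F)$ of $N_2\bs\SL_2(F)$. The map $(a,b,c,h)\mapsto\xi(a,b,c)\cdot h$ is a diffeomorphism from $F^3\times(\Sigma\times N)$ onto $\{\xi_1\ne0\}$. So
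\[
\Phi(a,b,c)=\abs{162}\int_{\Sigma\times N}\omega(h)\phi(\xi^*(a,b,c))\theta(h)\,dh
\]
defines a surjection.

Given $(a,b,c)$ and $t\in F$, there is a unique $h_t=(n(t),u)$ that keeps $\xi(a,b,c)$ in this family of points. When $c=0$ it has $x=-at$, $y=bt$, $m=(\rho^2-1)abt^2$, and \eqref{eq coords} gives
\[
\xi(a,b)\cdot h_t=\xi(a,b,abt),\qquad W=(b-a)t-2a^2b^2t^3.
\]
With $c=abt$ this is the phase \eqref{eq relphase} for $\zeta=1$. Hence $\I_\phi=\Ai_1\Phi$; the constant is $\abs{54^2/18}$.

By the cocycle relation and continuity, $h_t$ always moves $c$ to $c+abt$, and its phase is the increment of \eqref{eq relphase}. For $ab=0$ the stabilizer is therefore $\{h_t\}$, to which we give the measure $dt$, and its character is $\psi((b-a-6c^2)t)$. The last assertion follows.
\end{proof}

\subsection{The isolated orbits}

\begin{lemma}\label{lem three}
For $i=1,2,3$ there is $\phi_i\in\swrz(F^8)$ such that $\I_{\phi_i}=A_{\rho^i}$ near the origin, $\O(\xi[i],\phi_i)>0$, and $\O(\xi[j],\phi_i)=0$ for $j\ne i$.
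\end{lemma}

\begin{proof}
For $i=3$ use Lemmas~\ref{lem airy} and~\ref{lem chart}.

For $i=2$ let $\phi$ be supported where some $p_{ij}\ne0$. Its integrals over the orbits of $\xi[1]$ and $\xi[3]$ vanish. On the orbit of $\xi(a,b)$ we have $p_{12}=-a$, $p_{13}=-b$, $p_{14}=-r-\rho^2s$ and $p_{23}=-r-s$. Using these as coordinates, write
\[
\int_{\SL_2(F)}\phi(\xi g)\,dg=\Psi(a,b,r,s,p_{24},p_{34}),\qquad\Psi\in\swrz(F^6).
\]
As $m$ varies, $(p_{24},p_{34})=(xp_{14}-am,\,-yp_{14}-bm)$ runs over the line
\[
\Lambda:=ap_{34}-bp_{24}+(r+s)p_{14}=0,
\]
and $dm$ is the delta measure of $\Lambda$. On this line
\[
abW=ar(1+2p_{34})+bs(1+2\rho p_{24})+2rs\bigl(r-s+(1-\rho)p_{14}\bigr).
\]
Use this formula to define $W$ off the line, and write the delta measure as $\abs{2/ab}\int\psi(2c\Lambda/ab)\,dc$. With $R=r+c$ and $S=s-\rho^2c$ we have
\[
abW+2c\Lambda=(\rho^2b-a)c-2c^3+aR(1+2p_{34})+bS(1+2\rho p_{24})+RS\,l(r,s,c)
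\]
for a linear form $l$. Indeed, the part of the left side not involving $a,b$ is a cubic form in $r,s,c$, which reduces to $-2c^3$ on each of the planes $R=0$ and $S=0$.

Substitute $R=bw_1$ and $S=aw_2$. Then $\abs{ab}\O(\xi(a,b),\phi)$ becomes an integral over $c$ with the phase \eqref{eq relphase} for $\zeta=\rho^2$ and the amplitude
\[
\abs2\iint\Psi\cdot\psi\bigl(w_1(1+2p_{34})+w_2(1+2\rho p_{24})+w_1w_2l\bigr)\,d(p_{24},p_{34})\,d(w_1,w_2).
\]
The inner integral is a partial Fourier transform of $\Psi$, so the amplitude lies in $\swrz(F^3)$. Its value at $0$ is $\abs2^{-1}\Psi(0,0,0,0,-\frac12\rho^2,-\frac12)$, a positive multiple of $\O(\xi[2],\phi)$. This gives $\phi_2$.

For $i=1$ let $\phi^\flat(\cdot\,;v_1,v_2)=\int\phi(\cdot\,,(v_1,m))\psi(2mv_2)\,dm$, and define $\phi^\sharp$ by $(\phi^\sharp)^\flat(\cdot\,;v_1,v_2)=\phi^\flat(\cdot\,;v_2,v_1)$. Then $\sharp$ is the symplectic Fourier transform in $\xi_4$, so it commutes with $\SL_2(F)$. By \eqref{eq coords}, $\O(\xi(a,b),\phi)$ is the integral over $g\in\SL_2(F)$ and $x,y\in F$ of
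\[
(\omega(g)\phi)^\flat\bigl(e_2,(a,x),(b,-y);\,r+\rho^2s,\,r+\rho s\bigr)\,\psi(x+y+2xy(r-s)).
\]
So replacing $\phi$ by $\phi^\sharp$ has the same effect as replacing $\rho$ by $\rho^2$. Up to positive constants, the integrals $\O(\xi[i],\phi)$ for $i=1,2,3$ are the integrals over $N_2\bs\SL_2(F)$ of
\[
\phi^\flat(0,e_2,\rho^2e_2;0,\tfrac12\rho),\quad \phi^\flat(0,e_2,\rho e_2;\tfrac12\rho^2,0),\quad \int\phi^\flat(e_2,xe_2,-ye_2;0,0)\psi(x+y)\,dx\,dy,
\]
with $\phi$ replaced by $\omega(g)\phi$. Making both replacements interchanges the first two and fixes the third. So we may take $\phi_1=\phi_2^\sharp$, with $\phi_2$ constructed for $\rho^2$.
\end{proof}

\section{Formulas for the orbital integrals on the cubic cover of $\SL_3(F)$}\label{s:met}

\subsection{The one parameter families}
Put $\Delta(r)=\abs3^{1/2}\abs r^2\psi(-3/r)$.

\begin{lemma}\label{lem away}
Here $F=\C$ is allowed. If $f\in\swrz(G')$ is supported away from the fiber over the origin, then $\J_f=\Ai_1\Phi$ for some $\Phi\in C_c^\infty((F^2\setminus0)\times F)$ such that, for $r\in F^*$,
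\[
\Phi(r^2,0,r)=\Delta(r)\,\O'(\gamma_2(-r^{-1}),f),\qquad\Phi(0,r^2,r)=\Delta(r)\,\O'(\gamma_1(r),f).
\]
\end{lemma}

\begin{proof}
Suppose that $\varphi\in C_c^\infty(F^*\times F)$ vanishes to infinite order on $b=0$; for nonarchimedean $F$ this means that it vanishes near $b=0$. Multiply $\abs{ab}\varphi(a,b)$ by a bump function of $c$ and by the inverse of the Airy exponential. This gives a smooth $\Phi$, vanishing on $b=0$, with $\Ai_1\Phi=\varphi$. The remark settles the case of $f$ supported on the big cell.

By a partition of unity and \eqref{eq star}, we may now assume that $f$ is supported near a point with $a\ne0=b$. Let $V=\{u\in N:u_{23}=0\}$ and
\[
g(a,b,x)=\s(\diag(-x^{-1},-x/a,a))\,\s(y_1(b/x))\,\s\sm{}{I_2}{1}{}.
\]
Then $(u,a,b,x,v)\mapsto ug(a,b,x)v$ is a chart $N\times F^*\times F\times F^*\times V\to G'$ that covers all such points modulo $\mu_3$. Put
\[
f_1(a,b,x)=\int_{N\times V}f(ug(a,b,x)v)\theta(uv)\,du\,dv,
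\]
so that $f_1(r^2,0,r)=\O'(\gamma_2(-r^{-1}),f)$. For $b\ne0$, \eqref{eq cocycle} gives
\[
g(a,b,x)=(b,x)\cdot\bigl(1+\tfrac a{bx}E_{12}\bigr)\,\gamma(a,b)\,\bigl(1+\tfrac xbE_{23}\bigr).
\]
Therefore
\begin{equation}\label{eq kloos}
\J_f(a,b)=\abs b^{-1}\int f_1(a,b,x)\,(b,ax)\,\psi\Bigl(\frac{x+a/x}{b}\Bigr)dx.
\end{equation}

The part of $f_1$ away from $x^2=a$ gives a function $\varphi$ as in the first paragraph. Near a point with $x^2=a$ the element $ax$ is a cube. If $r$ is the branch of $\sqrt a$ close to $x$, then
\[
x+\frac ax=2r+\frac{(x-r)^2}x,\qquad 3c-\frac{c^3}a=2r-\frac{(c-r)^2(c+2r)}a.
\]
Since $-3$ is a square, there is an analytic change of variable $x=x(a,c)$ that identifies the two phases, with $\partial x/\partial c=\sqrt{-3}$ at $c=r$. For the part of $f_1$ near this point take $\Phi=\abs a\psi(-3c/a)\abs{\partial x/\partial c}f_1$.
\end{proof}

\subsection{Coordinates on the big cell}
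Write an element of $B^-\subset\SL_3(F)$ as
\[
g=\begin{pmatrix}1/P&&\\x/Q&P/Q&\\a&y&Q\end{pmatrix},\qquad\text{so that}\qquad aP+bQ=xy.
\]
If $g=t\bar u$, let $\tilde g$ be the product of $\s(t)$ with the canonical lift of the unipotent element $\bar u$. This is a continuous section over $B^-$. Put $f_N(g)=\int_Nf(u\tilde g)\theta(u)\,du$.

\begin{lemma}
Let $d\mu$ be the delta measure of $aP+bQ-xy$ in the variables $x,y,P,Q$. Then
\begin{equation}\label{eq quadric}
\J_f(a,b)=\abs{ab}^{-1}\int f_N(g)\,\kappa\,\psi\Bigl(\frac{x+y/P}b+\frac{y+x/Q}a\Bigr)d\mu,
\end{equation}
where
\begin{equation}\label{eq kappa}
\kappa=(a,b)\bigl(y,\tfrac{bQ}{aP}\bigr)(b,P)(Q,P)=\bigl(\tfrac xy,\tfrac{bQ}{aP}\bigr)(P,b)(Q,a)(P,Q).
\end{equation}
\end{lemma}

\begin{proof}
We have $\s(g)=u_1\gamma(a,b)u_2$. The superdiagonal entries of $u_1$ are $y/(Pb)$ and $x/(Qa)$, and $u_2$ has coordinates $(y/a,\,x/b,\,Q/a)$. This gives the phase and the measure.

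By \eqref{eq cocycle}, the canonical lift of $y_1(r_1)y_2(r_2)y_1(r_3)$ is $(r_1,r_3)$ times its image under $\s$. For $\bar u$ we have $r_1=bQ/(Py)$ and $r_3=a/y$. Also $\sigma(t,\bar u)=(1/P,b/P)(P/Q,a/Q)$. The product of these two factors with the transfer factor $(b,a)$ is the first expression for $\kappa$. The second follows from the Steinberg relation $(aP/xy,\,bQ/xy)=1$.
\end{proof}

Writing $d\mu$ as $\abs{ab}^{-1}\int\psi(\lambda(aP+bQ-xy)/ab)\,d\lambda$ turns the phase in \eqref{eq quadric} into
\begin{equation}\label{eq E}
E=\frac{z_1+z_2+z_3}b+\frac{z_1'+z_2'+z_3'}a-\frac D{ab},\qquad
\begin{aligned}z&=(\lambda P,\,y/P,\,x),\\ z'&=(\lambda Q,\,x/Q,\,y),\end{aligned}
\end{equation}
where $D=\lambda xy=z_1z_2z_3=z_1'z_2'z_3'$. For $\abs P=\abs Q=1$ the measure is
\begin{equation}\label{eq measure}
d(x,y,\lambda,P,Q)=dD\ \frac{dz_2\,dz_3}{\abs{z_2z_3}}\ \frac{dz_2'\,dz_3'}{\abs{z_2'z_3'}}.
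\end{equation}
With $\nu=-a/b$ we may also write
\begin{equation}\label{eq linear}
E=a^{-1}\bigl[\lambda(Q-\nu P)+y(1-\nu/P)+x(1/Q-\nu)\bigr]-D/ab.
\end{equation}

\subsection{The isolated orbits}

\begin{lemma}\label{lem germ}
For $\zeta\in\mu_3$ there is $f_\zeta\in\swrz(G')$ such that $\J_{f_\zeta}=A_{\zeta^{-1}}$ near the origin, $\tau_\zeta(f_\zeta)=1$, and $\tau_{\zeta'}(f_\zeta)=0$ for $\zeta'\ne\zeta$.
\end{lemma}

\begin{proof}
By \eqref{eq iota} and the identity $A_1(\zeta^{-1}a,\zeta b)=A_{\zeta^{-1}}(a,b)$, it suffices to treat $\zeta=1$. Let $U=1+\p^n$ with $n$ large, so that $U$ consists of cubes. Choose $f$ supported over $NB^-$ such that $f_N$ is the characteristic function of $\{a,x,y\in\O,\ P,Q\in U\}$. On this set $\kappa=(x/y,b/a)$. Let $R=C\max(\abs a,\abs b)$ with $C$ a large power of $q$, and then let $a,b$ be small. We insert $\lambda$ as above, integrate first over $P$ and $Q$, and compute $\abs{ab}^2\J_f(a,b)$ in two parts.

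\emph{The region $\max(\abs x,\abs y,\abs\lambda)>R$.} For $C$ large, $\int_U\psi(\alpha P+\beta/P)\,dP=0$ whenever $\max(\abs\alpha,\abs\beta)>C$ and $\beta\notin\alpha U$. Applying this to $P$ and to $Q$ leaves only $x,y\in\lambda U$, where $\kappa=1$. Let $c$ be the cube root of $D$ close to $\lambda$. Then $R<\abs c\le1$, and $(z/c,z'/c)$ runs over a fixed small neighborhood of the identity in the product of two copies of the torus $\alpha_1\alpha_2\alpha_3=1$.

On this torus $\sum\alpha_i$ has an isolated critical point at the identity, with value $3$ and quadratic term $(u-\rho v)(u-\rho^2v)$. By stationary phase the integral over $z$ and $z'$ is $\abs3^{-1}\abs{ab/c^2}\psi(3c/a+3c/b)$. Since $dD=\abs{3c^2}dc$, this region contributes
\[
\abs{ab}\int_{R<\abs c\le1}\psi\Bigl(\frac{3(a+b)c-c^3}{ab}\Bigr)dc.
\]

\emph{The region $\max(\abs x,\abs y,\abs\lambda)\le R$.} We must show that it gives the same expression integrated over $\abs c\le R$. By the vanishing just used, this region corresponds to the part $\abs x,\abs y\le R$ of \eqref{eq quadric}.

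If $\nu\notin U$, that part is empty, because $\abs{aP+bQ}\geq q^{-n}\max(\abs a,\abs b)>R^2$. The integral over $c$ also vanishes, because $c\mapsto c-c^3/(3(a+b))$ is an isometry of the ball and $\psi(3(a+b)c/ab)$ is non-trivial on it.

If $\nu\in U$, then $\kappa=1$ and the cubic terms $D/ab$ and $c^3/ab$ may be dropped. Let $\mathfrak r$ be the ball of radius $R$, let $\mathfrak r^\perp$ be its annihilator under $\psi$, and put $\mathfrak a=a\mathfrak r^\perp$, so that $1+\mathfrak a\subset U$. By \eqref{eq linear}, integration over $x,y,\lambda$ imposes $P\equiv\nu$, $Q\equiv\nu^{-1}$ and $\nu^3\equiv1$ modulo $\mathfrak a$. The last condition means $3(a+b)/ab\in\mathfrak r^\perp$. When it holds, the integral is $\vol(\mathfrak r)^3\vol(\mathfrak a)^2=\abs{ab}\vol(\mathfrak r)$, as required.
\end{proof}

\section{Comparison of the orbital integrals}\label{s:transfer}

Let $\M$ be the space of $(H,\theta^{-1})$-coinvariants of $\omega$. Let $\B$ be the quotient of $\swrz(G')$ by the relations $\delta_u*f=f*\delta_u=\theta(u)f$, where $\delta_u$ is the point mass at $u\in N$. All the orbital integrals factor through these spaces.

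\begin{proposition}\label{prop transfer}
The maps $\I$ and $\J$ are injective on $\M$ and $\B$, and they have the same image. If $\phi\leftrightarrow f$, then for $r\in F^*$ and $i=1,2,3$,
\begin{align}
\abs{162}\,\O(\xi^*(0,r^2,r),\phi)&=\Delta(r)\,\O'(\gamma_1(r),f),\label{eq sing1}\\
\abs{162}\,\O(\xi^*(r^2,0,r),\phi)&=\Delta(r)\,\O'(\gamma_2(-r^{-1}),f),\label{eq sing2}\\
\O(\xi[i],\phi)&=C_i\,\O'(\s(\rho^{-i}I_3),f).\label{eq sing3}
\end{align}
Here the $C_i$ are positive constants determined by the choice of measures.
\end{proposition}

\begin{proof}
The spaces $\M$ and $\B$ are non-degenerate modules over the algebra $\swrz(F^2)$ of functions of $(a,b)$, and $\I,\J$ are module maps. So everything may be checked on stalks. The dual of a stalk is the space of equivariant distributions on the fiber. Its dimension is at most the number of relevant orbits in the fiber \cite[\S6]{BZ}, since all stabilizers are unimodular.

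At a point with $ab\ne0$ each fiber is one orbit and there is nothing to prove. At a non-zero point with $ab=0$, the relevant orbital integrals are linearly independent, so they are coordinates on the stalks. By Lemmas~\ref{lem airy}, \ref{lem chart} and \ref{lem away}, both stalks map isomorphically onto the space of germs of functions $\Ai_1\Phi$, and the coordinates are related by \eqref{eq sing1} and \eqref{eq sing2}.

At the origin both stalks have dimension at most three. By Lemmas~\ref{lem airy}, \ref{lem three} and \ref{lem germ}, the $\phi_i$ and the $f_\zeta$ are bases, and they map to the independent germs $A_\zeta$. This also gives \eqref{eq sing3}.
\end{proof}

This proves Theorem~\ref{thm main}(1). From now on we identify $\M$ with $\B$, and we write $T_z$ for the operator on $\B$ by which $z\in\ZZ$ acts.

\section{The algebra of orbital integrals}\label{s:alg}

\subsection{The product and the inner product}
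We use the compact subgroups of Rodier \cite{Ro}. Let $d=\diag(\varpi^{-2},1,\varpi^2)$ and $K_m=1+\varpi^mM_3(\O)$. On $d^mK_md^{-m}$ the formula $\theta_m(j)=\psi(j_{12}+j_{23})$ defines a character that is trivial on scalars. Let $J_m$ be the image of this group in $G$.

For large $m$ we also regard $J_m$ as a subgroup of $\SL_3(F)$, through $j\mapsto j\det(j)^{-1/3}$. We lift it to $G'$ by conjugating a fixed splitting over a small open subgroup. The lift agrees with $\s$ on $N$ and with $g\mapsto\tilde g$ on $B^-$. The groups $N_m=J_m\cap N$ exhaust $N$, the groups $J_m\cap B^-$ shrink to $1$, and $J_m=N_m(J_m\cap B^-)$. Let $v_m=\vol(N_m)$, and let $\epsilon_m$ be the idempotent of $(J_m,\theta_m)$ in the Hecke algebra of $G$ or $G'$.

\begin{lemma}\label{lem rodier}
For large $m$ we have $\epsilon_m*\delta_u*\epsilon_m=0$ for all $u\in N\setminus N_m$.
\end{lemma}

\begin{proof}
Conjugate by $d^{-m}$. The character becomes $1+Y\mapsto\psi(\varpi^{-2m}\operatorname{tr}XY)$ on $K_m$, with $X=E_{21}+E_{32}$. If $u\in N$ intertwines it, then by duality of lattices $uX_1=X_2u$ for some $X_1\equiv X_2\equiv X\bmod\p^m$. Let $v$ be the first standard column vector. Then $u$ takes $v,X_1v,X_1^2v$ to $v,X_2v,X_2^2v$. Both are bases of $\O^3$ congruent to the standard one, so $u\in K_m$.

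If $u$ intertwines the character in $G'$, then it intertwines its cube in the linear group. The same argument gives $u\equiv1\bmod 3^{-1}\p^m$. So $u$ lies in the subgroup over which we split the cover, and the linear case applies.
\end{proof}

It follows that $\epsilon_m\epsilon_{m'}\epsilon_m=(v_m/v_{m'})\epsilon_m$ for $m'\ge m$. Hence, for a smooth representation $V$, the spaces $\epsilon_mV$ inject into $V_{N,\theta}$, and their images increase and exhaust it. If $V$ has an invariant Hermitian form $(\cdot,\cdot)$, then
\[
\langle v,v'\rangle=\int_{N_m}(uv,v')\bar\theta(u)\,du\qquad(m\gg0)
\]
is a well defined Hermitian form on $V_{N,\theta}$, equal to $v_m(\cdot,\cdot)$ on $\epsilon_mV$. The same holds with $\bar\theta$ in place of $\theta$.

Apply this on both sides of $\swrz(G')$, with the $L^2$ form. Then $\B$ is the increasing union of the images $\B_m$ of $\epsilon_m\swrz(G')\epsilon_m$. For $f_1,f_2$ in the latter algebra put
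\[
[f_1][f_2]=v_m[f_1*f_2],\qquad[f_1]^*=[f_1^*].
\]
These definitions do not depend on $m$. So $\B$ is a $*$-algebra, and $\B_m=1_m\B1_m$ for the self-adjoint idempotent $1_m=v_m^{-1}[\epsilon_m]$. By Lemma~\ref{lem rodier}, $\tau([f_1])=v_mf_1(1)$. Hence $\tau$ is a trace, and the form on $\B$ is
\[
\langle\varphi,\varphi'\rangle=\tau(\varphi\varphi'^*).
\]
It is positive definite.

On $\M$ we use the form deduced from $(\phi,\phi')=\int_{\SL_2(F)}\int_{F^8}\phi(\xi g)\overline{\phi'(\xi)}\,d\xi\,dg$. The adjoint of $z\in\ZZ$ for this form is $z^*$, where $*$ is the usual involution of $\ZZ$.

\begin{lemma}\label{lem isom}
The forms on $\M$ and $\B$ agree up to a positive constant. In particular $\langle T_z\varphi,\varphi'\rangle=\langle\varphi,T_{z^*}\varphi'\rangle$ on $\B$.
\end{lemma}

\begin{proof}
We show that $\langle\phi,\phi\rangle$ and $\langle f,f\rangle$ are constant multiples of the integrals of $\abs{\I_\phi}^2$ and $\abs{\J_f}^2$ against $\abs{ab}\,da\,db$. For functions supported where $ab\neq0$ this is Fubini's theorem: on either side the ambient measure is a multiple of $\abs{ab}\,da\,db$ times the measure on the orbit.

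In general, multiply by the characteristic function of $\abs{ab}\ge\varepsilon$ and let $\varepsilon\to0$. All these truncations are fixed by one open subgroup of the diagonal torus, on both sides in the case of $f$. Averaging over it restricts the integrals over $N$ to a region $\abs x,\abs y\le C$ that is independent of $\varepsilon$. By dominated convergence, it remains to check absolute convergence over the center of $N$ (compare \cite[\S6.3]{SV}). Put $u(z)=1+zE_{13}$.

The set of $\xi\in\O^8$ with $\xi\cdot(g,u(z))\in\O^8$ has volume at most $\min(\|g\|^{-4},\|g\|^{-2}\abs z^{-2})$. Its integral over $z$ is $O(\|g\|^{-3})$, which is integrable on $\SL_2(F)$. For compact $\Omega\subset\SL_3(F)$, the Cartan decomposition shows that $u(z_1)\Omega u(z_2)\cap\Omega$ has volume $O(\max(1,\abs{z_1},\abs{z_2})^{-4})$. This is integrable on $F^2$.
\end{proof}

\begin{lemma}\label{lem center}
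The algebra $\ZZ'$ acts faithfully on $\B$. Every operator on $\B$ that commutes with left and right multiplication comes from $\ZZ'$.
\end{lemma}

\begin{proof}
Fix a block, and let $I(\chi)$ be its family of representations induced from unramified twists of a cuspidal one. The dimension $n$ of $\epsilon_mI(\chi)$ does not depend on $\chi$. It is positive for large $m$ exactly when the block contains a generic irreducible representation. This gives faithfulness.

An operator as in the statement acts on $\B_m$ by a central element $x$ of $\epsilon_m\swrz(G')\epsilon_m$. If $n>0$, the function $n^{-1}\operatorname{tr}(x\,|\,I(\chi))$ is regular in $\chi$ and depends only on the cuspidal support. So it is an element $z'$ of the center of the block. By Schur's lemma $x-z'\epsilon_m$ kills the irreducible $I(\chi)$. These are Zariski dense in the family, so it kills every $I(\chi)$, and $x=z'\epsilon_m$ on the block. For the same reason $z'$ does not depend on $m$.
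\end{proof}

\subsection{A finiteness property}
Let $\ZZ_c\subset\ZZ$ be the ideal of elements supported on finitely many blocks.

\begin{proposition}\label{prop finite}
For $z\in\ZZ_c$ there is a unique $\beta(z)\in\B$ such that $\tau(T_z\varphi)=\tau(\beta(z)\varphi)$ for all $\varphi\in\B$.
\end{proposition}

By \eqref{eq sing3}, $\tau$ is a multiple of $\ell=\O(\xi[3],\cdot)$. The proposition rests on the next lemma. Its proof adapts the approximation of degenerate Whittaker functionals by M\oe glin and Waldspurger \cite{MW1}.

\begin{lemma}\label{lem smooth}
For every compact open subgroup $K_0\subset G$ there is $y\in\swrz(F^8)$ such that $\ell(\phi)=(\phi,y)$ for all $K_0$-invariant $\phi$.
\end{lemma}

\begin{proof}
Let $L_n\subset F^8$ be the product of the ideals $\p^{kn}$ for $k=7,1,5,-1,5,-1,3,-3$, and put
\[
y_n(\xi)=\psi(\xi_{3,2}-\xi_{2,2})\,\triv_{L_n}(\xi-\xi[3]).
\]
We prove two statements.
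\begin{itemize}
\item[(i)] There are constants $C_n>0$ such that $(\phi,y_n)=C_n\ell(\phi)$ for $n\ge n(\phi)$.
\item[(ii)] There are $C$ and $n_0$ such that $(\phi,y_{n+1})=C(\phi,y_n)$ for all $n\geq n_0$ and all $K_0$-invariant $\phi$.
\end{itemize}
Together they show that, on $K_0$-invariant vectors, $\ell$ vanishes on the kernel of $(\cdot,y_{n_0})$. This proves the lemma.

(i) For $v=(a_2,a_3,a_4,a_2^*,a_3^*,a_4^*)\in F^6$ let $\mathbf q(v)=\sum a_ia_i^*$ and
\[
\hat\phi_g(v)=\int\omega(g)\phi\bigl(e_2,(a_2,x_2),(a_3,x_3),(a_4,x_4)\bigr)\,\psi\Bigl(\sum a_i^*x_i\Bigr)\,dx.
\]
Then $\hat\phi_{n(t)g}(v)=\psi(-t\mathbf q(v))\hat\phi_g(v)$. Also $\ell(\phi)=\int_{N_2\bs\SL_2(F)}\hat\phi_g(v_0)\,dg$ with $v_0=(0,0,0,1,-1,0)$.

The function $y_n$ is invariant under the group of matrices $\sm{t^{-1}}0st$ with $s\in\p^{7n}$ and $t\in1+\p^n$. This group acts simply transitively on the values of $\xi_1$ in the support. So the Plancherel formula shows that $(\phi,y_n)$ is a positive multiple of
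\[
\int_{\SL_2(F)}\int_{\Omega_n}\hat\phi_g(v)\,dv\,dg,
\]
where the $\Omega_n$ are compact open neighborhoods shrinking to $v_0$. For $v\in\Omega_1$ the Iwasawa decomposition confines $g$ to a compact subset of $N_2\bs\SL_2(F)$. On a compact set of representatives, $\hat\phi_g$ is constant on $\Omega_n$ for large $n$. The integral is then $\ell(\phi)$ times the Leray volume of $\Omega_n\cap\{\mathbf q=0\}$.

(ii) Let $\h$ be the Heisenberg representation of the symplectic space $F^2\otimes\mathfrak{sl}_3(F)$ on $\swrz(F^8)$. Let $\mathbf d=(\diag(\varpi^{-3},\varpi^3),d)\in\SL_2(F)\times G$. Then $y_n$ is a multiple of $Y_n(\triv_{\O^8})$, by the $n$-th power of a constant, where
\[
Y_n(\phi')=\h(w)\omega(\mathbf d^n)\phi'.
\]
Here $\h(w)$ is translation by $\xi[3]$ followed by multiplication by $\psi(\xi_{3,2}-\xi_{2,2})$. From the weights of the diagonal tori we read off that $\mathbf dw=\varpi w$ and
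\[
w=e\otimes E_{31}+e'\otimes X_0,\qquad X_0=c_1E_{12}+c_2E_{23},\quad c_1c_2\ne0,
\]
for a basis $e,e'$ of $F^2$.

The vector $w$ is orthogonal to $gw$ for every $g\in\SL_2(F)$ and every $g\in B^-$. Hence $\Lambda=(\mathfrak{sl}_2\oplus\mathfrak b^-)w$ is isotropic. No non-zero element of $\mathfrak b^-$ preserves the plane spanned by $E_{31}$ and $X_0$ and has trace zero on it; this is checked separately in the degrees $0,-1,-2$. So $\dim\Lambda=8$, and $\Lambda$ is a Lagrangian, stable under $\mathbf d$.

Let $X$ lie in $\mathfrak{sl}_2$ or in $\mathfrak b^-$, and choose $g_n=1+\varpi^nX+O(\varpi^{2n})$ in the corresponding group. The vector $\varpi^{-n}(g_nw-w)$ is orthogonal to $w$ and tends to $Xw$. Since $Y_n(\phi')=\omega(\mathbf d^n)\h(\varpi^{-n}w)\phi'$, we get
\[
\omega(\mathbf d^ng_n\mathbf d^{-n})Y_n(\phi')=Y_n(\h(Xw)\phi')
\]
for $n$ large in terms of $X$ and $\phi'$. Moreover $\mathbf d^ng_n\mathbf d^{-n}\in\SL_2(F)\times K_0$ for large $n$.

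Let $V_0$ be the span of the vectors $\h(Xw)\phi'-\phi'$. We have shown that, for each $\phi''\in V_0$ and all large $n$, $Y_n(\phi'')$ is orthogonal to all $K_0$-invariant vectors. By the Stone--von Neumann theorem $V_0$ has codimension one, and it is stable under $\mathbf d$. So $\omega(\mathbf d)\triv_{\O^8}$ is a multiple of $\triv_{\O^8}$ modulo $V_0$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop finite}]
Let $e\in\ZZ_c$ be an idempotent with $ez=z$, and let $V$ be the $\SL_2(F)$-coinvariants of $e\,\swrz(F^8)$. A non-zero functional $\lambda$ on $e\M=V_{N,\bar\theta}$ defines a non-zero map from the compactly induced representation $\operatorname{ind}_N^G\theta$ to the contragredient of $V$. Each Bernstein component of $\operatorname{ind}_N^G\theta$ is finitely generated \cite{BH}. Lifting generators to $\swrz(G)$, we get finitely many $h_i$, independent of $\lambda$, such that $\lambda$ is non-zero on $\sum h_iV$. So $e\M$ is the image of the vectors fixed by one open subgroup. Therefore $e\M=\epsilon_mV$ for some $m$, with $\epsilon_m$ formed from $\bar\theta$.

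By Lemma~\ref{lem smooth}, $\ell=(\cdot,y)$ on $\epsilon_mV$, and we may replace $y$ by $\epsilon_mey$. So there is $\varphi_0\in\B$ with $\tau(T_e\varphi)=\langle\varphi,\varphi_0\rangle$ for all $\varphi$. By Lemma~\ref{lem isom} we may take $\beta(z)=(T_{z^*}\varphi_0)^*$. Uniqueness holds because the form is definite.
\end{proof}

\section{Positive eigenfunctionals}\label{s:global}

Choose a global field $k\supset\mu_3$ with a place $v_0$ such that $k_{v_0}=F$. Let $\A$ be its ring of adeles, and write $[X]=X(k)\bs X(\A)$.

In proving Theorem~\ref{thm main}(2) we may replace $\psi(x)$ by $\psi(t^6x)$ with $t\in\O^*$. Indeed, after dilating $F^8$ by $t^3$ and conjugating by $\diag(t^6,1,t^{-6})$, this change rescales the variables of $\I$ and $\J$ by the same factor. These operations commute with $\ZZ$ and preserve $\ZZ'$. So we assume that $\psi$ is the component at $v_0$ of a character of $k\bs\A$.

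A functional $J$ on $\B$ is a \emph{positive eigenfunctional} if $J(\varphi\varphi^*)\ge0$ for all $\varphi$, and $J\circ T_z=\chi(z)J$ for a character $\chi$ of $\ZZ$ with $\chi(z^*)=\overline{\chi(z)}$.

\begin{proposition}\label{prop global}
The positive eigenfunctionals separate the points of $\B$. On each finite dimensional subspace of $\B$, the trace $\tau$ is an absolutely convergent sum of positive eigenfunctionals.
\end{proposition}

Let $\infty$ be the set of archimedean places if $k$ is a number field; they are all complex. If $k$ is a function field, let $\infty$ consist of one place, other than $v_0$, at which $\psi$ is unramified. Fix two further places $v_1,v_2$ of residual characteristic greater than $3$ at which $\psi$ is unramified.

\subsection{The relative side}
We consider $\phi=\otimes\phi_v\in\swrz(\A^8)$ such that, for $w\in\infty$, $\phi_w$ has compact support away from the fiber over the origin. Put
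\[
\Theta_\phi(x)=\int_{[\SL_2]}\sum_{\xi\in k^8}\omega(g,x)\phi(\xi)\,dg,\qquad x\in\SO_8(\A).
\]
Pass to the model of $\omega$ in which $\SO_8$ acts linearly. There the term of the theta series indexed by $0$ is an integral of $\phi$ over points with all $p_{ij}=0$, so it vanishes. Hence the series decreases rapidly in $g$, and $\Theta_\phi$ has uniform moderate growth.

\begin{lemma}\label{lem reg}
There is $h_0\neq0$ in $\H_{v_2}$ such that $\Theta_\phi\circ\Ad$ is a smooth vector of $L^2([G])$ whenever $\phi_{v_2}=\omega(h_0*h_0^*)\phi_\circ$.
\end{lemma}

\begin{proof}
Let $\lambda$ be one of the cocharacters $(1,0,0)$, $(1,1,0)$, $(2,1,0)$ of $T$. It defines parabolic subgroups $P_\lambda=M_\lambda U_\lambda\subset G$ and $Q_\lambda\subset\SO_8$.

At a point of a Siegel set of $G$, let $\alpha\le\alpha'$ be the absolute values of the two simple roots. For a suitable Borel subgroup containing $\Ad(B)$, the simple roots of $\SO_8$ have absolute values $\alpha,\alpha'/\alpha,\alpha,\alpha$. The second root defines $Q_\lambda$ for one of the first two cocharacters, and the other three define $Q_\lambda$ for the third. Now $\max(\alpha,\alpha'/\alpha)\ge\alpha'^{1/2}$. By the approximation by constant terms \cite[\S I.2]{MW2}, at each point $\Theta_\phi$ differs from one of the three constant terms $(\Theta_\phi)_{Q_\lambda}$ by $O(\alpha'^{-A})$, for every $A$. The same holds for derivatives. So it suffices to find, for each $\lambda$, a non-zero element of $\H_{v_2}$ that kills $(\Theta_\phi)_{Q_\lambda}\circ\Ad$ whenever $\phi_{v_2}=\phi_\circ$, and to let $h_0$ be their product.

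The $\SL_2$-coinvariants of $\omega_{v_2}$ have finite length under $\SO_8(k_{v_2})$ \cite[Chapter 3]{MVW}, and so do their Jacquet modules. Hence the constant term is killed by a fixed non-zero polynomial in left translation by $\lambda(\varpi_{v_2})$. Its restriction to $G$ is left $U_\lambda(\A)$-invariant, so $\H_{v_2}$ acts on it through the spherical Hecke algebra of $M_\lambda$. That algebra is a domain which is integral over $\H_{v_2}$. So the ideal generated by our polynomial contains a non-zero element of $\H_{v_2}$.
\end{proof}

\subsection{The metaplectic side}
For $f=\otimes f_v$ on the adelic cover, the Kuznetsov distribution is
\[
J(f)=\int_{[N]\times[N]}\sum_{\gamma\in\SL_3(k)}f(u_1^{-1}\gamma u_2)\theta(u_1^{-1}u_2)\,du_1\,du_2=\sum_\gamma\prod_v\O'(\gamma,f_v).
\]
The last sum is over the relevant rational orbits. Here $\SL_3(k)$ is embedded by the product of the local sections $\s$.

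We fix two components of $f$ once and for all. Let $f_{v_1}$ be the idempotent attached to a generic cuspidal representation of $\SL_3$ over the residue field, conjugated by $\diag(\varpi_{v_1}^{-1},1,\varpi_{v_1})$ and chosen so that $\tau(f_{v_1})>0$. It is a self-adjoint cusp form. Let $f_{v_2}=h'*h'^*$ with $h'=\Sh_\circ(h_0)$. Then $\tau(f_{v_2})$ is the squared norm of $g\mapsto\int_Nh'(ug)\theta(u)\,du$. This function is non-zero, because the Whittaker coefficients of the basis of $\H'$ form a triangular system with ones on the diagonal \cite[\S5.2.3]{FO2}. So $\tau(f_{v_2})>0$.

Let $S$ be a finite set of places containing $\infty$, $v_0,v_1,v_2$, the places dividing $6$ and those where $\psi$ ramifies. Suppose that $f_v=f_\circ$ outside $S$. Because of $f_{v_1}$, only cusp forms contribute to $J(f)$. Hence
\[
J(f)=\sum_\eta J_\eta(f),
\]
an absolutely convergent sum over Hermitian characters $\eta$ of $\H^S=\otimes_{v\notin S}\H_v$. Here $J_\eta$ is the contribution of the genuine cusp forms on which $\H^S$ acts by $\eta$ through $\Sh_\circ$. Each $J_\eta$ is $(N\times N,\theta)$-equivariant and of positive type.

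\begin{lemma}\label{lem support}
Let $w\in\infty$, and fix the components of $f$ away from $w$. If the distribution $D(f_w)=J_\eta(f)$ is supported on the fiber over the origin, then $D=0$.
\end{lemma}

\begin{proof}
Suppose that $k_w=\C$. The fiber is the union of the Bruhat cells of $1$, $s_1$ and $s_2$, and its relevant points form the three cosets $\zeta N$. At every other point the character is non-trivial on the stabilizer, which acts unipotently on the normal space. By Bruhat's theory of transverse symbols (\cite[\S2]{Sha}, \cite{KV}), $D$ is supported on these cosets. So it is a distribution on $N\bs\SL_3(\C)$ with finite support. That is, $D(f_w)=\sum_\zeta\tau_\zeta(X_\zeta f_w)$ for left invariant differential operators $X_\zeta$.

Consequently $g\mapsto D(f_1*\delta_g*f_2)$ is a finite sum of matrix coefficients of $L^2(N\bs\SL_3(\C),\theta)$. By the Whittaker--Plancherel theorem (\cite[Chapter 15]{Wa}, \cite[\S2.14]{BP}) this representation has no irreducible subrepresentation, since $\SL_3(\C)$ has no discrete series. The same function is a finite sum of matrix coefficients of the space of cusp forms, which is a direct sum of irreducible representations. Disjoint unitary representations have no non-zero coefficient in common. So $D(f_1*f_2)=0$ for all $f_1,f_2$, and $D=0$.

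Suppose that $k$ is a function field. Then $D=\sum c_\zeta\tau_\zeta$. On a principal series block with central character $\chi$, this is $\sum c_\zeta\chi(\zeta)^{-1}$ times $\tau$. Cusp forms of a given level span a finite dimensional space, so $D$ is killed by a non-zero element of the center of the block. The functional $\tau$ is not, by Lemma~\ref{lem center} and the definiteness of the form. Since every $\chi$ occurs, all $c_\zeta$ vanish.
\end{proof}

\subsection{Separation of Hecke eigenvalues}

\begin{lemma}\label{lem eigen}
For each $\eta$ there is a character $\chi$ of $\ZZ$, with $\chi(z^*)=\overline{\chi(z)}$, such that $J_\eta(f)=0$ whenever $[f_{v_0}]\in(T_z-\chi(z))\B$ for some $z\in\ZZ$.
\end{lemma}

\begin{proof}
First suppose that each $f_w$, $w\in\infty$, is supported away from the fiber over the origin. Choose $\phi_v\leftrightarrow f_v$ at every place. At $\infty$ use Lemmas~\ref{lem chart} and~\ref{lem away}; at $v_2$ and outside $S$ use Theorem~\ref{thm FO}; elsewhere use Proposition~\ref{prop transfer}. Let $\mathcal W(\Theta)=\int_{[N]}\Theta(u)\theta(u)\,du$ for a function $\Theta$ on $[G]$, and write $\Theta_\phi$ also for $\Theta_\phi\circ\Ad$. We claim that
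\begin{equation}\label{eq RTF}
\mathcal W(\Theta_{\omega(h)\phi})=J(\Sh_\circ(h)*f)=\sum_\eta\eta(h)J_\eta(f),\qquad h\in\H^S.
\end{equation}
The left side unfolds to the sum of the orbital integrals over the relevant rational orbits, as in \cite[\S3]{FO1}. The unfolding converges absolutely, because only finitely many $\SL_2(k)$-orbits contribute and they are closed with trivial stabilizer. On neither side is there a contribution from the origin. The terms with $ab\ne0$ agree by Hilbert reciprocity. The remaining terms agree by \eqref{eq sing1} and \eqref{eq sing2}, which hold at every place, since $\prod_v\abs{162}_v=\prod_v\Delta_v(r)=1$ for $r\in k^*$.

By Lemma~\ref{lem reg} and the Dixmier--Malliavin theorem, the left side of \eqref{eq RTF} is a finite sum of matrix coefficients of $\H^S$ acting on $L^2([G])$. By the spectral theorem it is the integral of $\eta(h)$ against a finite complex measure on a compact space of Hermitian characters. By the Stone--Weierstrass theorem, \eqref{eq RTF} is an equality of measures. Comparing the masses at $\eta$ gives
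\[
J_\eta(f)=\mathcal W(\operatorname{pr}_\eta\Theta_\phi),
\]
where $\operatorname{pr}_\eta$ is the orthogonal projection to the $\eta$-eigenspace.

In a continuous family of Eisenstein series, the parameters with eigenvalue $\eta$ form a set of measure zero. So the eigenspace lies in the discrete spectrum. By strong multiplicity one \cite{JS} it lies in a single irreducible unitary representation $\pi$. Let $\chi$ be the character of $\ZZ$ on $\pi_{v_0}$; if the eigenspace is zero, any $\pi$ will do. Under the hypothesis of the lemma we can take $\phi_{v_0}\in(z-\chi(z))\swrz(F^8)$, and then $\operatorname{pr}_\eta\Theta_\phi=0$.

Finally, Lemma~\ref{lem support} removes the condition on the support of $f_w$, one place at a time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop global}]
If every $f_v$ with $v\ne v_0$ has the form $g*g^*$, then $f_{v_0}\mapsto J_\eta(f)$ is a positive eigenfunctional by Lemma~\ref{lem eigen}.

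Suppose that $[f_{v_0}]\ne0$. By Proposition~\ref{prop transfer} and weak approximation there are $a,b\in k^*$ with $\J_{f_v}(a,b)\ne0$ for $v=v_0,v_1,v_2$. Enlarge $S$ so that $a,b$ are units outside it. Choose the remaining $f_v$ with $\J_{f_v}(a,b)\ne0$, and with support at $\infty$ so small that no other rational orbit contributes. This is possible because $k^2$ is discrete in $\A^2$. Then $J(f)\ne0$, so some $J_\eta(f)\ne0$. Each of the remaining $f_v$ is a linear combination of functions $g*g^*$. So some positive eigenfunctional does not vanish on $[f_{v_0}]$.

Now let $f_{v_0}$ range over a finite dimensional space. Choose the remaining $f_v$ of the form $g*g^*$ with $\tau(f_v)>0$, and with support at $\infty$ so close to $1$ that only the orbit of $1$ contributes. Then
\[
\tau(f_{v_0})\prod_{v\ne v_0}\tau(f_v)=\sum_\eta J_\eta(f).\qedhere
\]
\end{proof}

\section{The unit elements in residual characteristic $2$}\label{s:two}

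In this section $p=2$.

\begin{proposition}\label{prop unit}
We have $\phi_\circ\leftrightarrow f_\circ$. Both $\I_{\phi_\circ}$ and $\J_{f_\circ}$ are symmetric, vanish outside $\O^2$, and for $\abs b\le\abs a\le1$ are equal to
\[
\begin{cases}A_1(a,b)&\abs a=1,\\ 2q&\abs b=\abs a=q^{-1},\\ 0&\abs b<\abs a=q^{-1},\\ \sum_\zeta A_\zeta(a,b)&\abs a\le q^{-2}.\end{cases}
\]
\end{proposition}

\subsection{The relative integral}
The substitution $\xi\mapsto\xi\diag(2,1)$ turns $\phi_\circ$ into $\triv_{\O^8}$ and removes the coefficient $2$ from $\cs$. So $\I_{\phi_\circ}(-27a,27b)$ is the integral $I(a,b;0,0)$ of \cite[\S6.1]{FO2} with that coefficient replaced by $1$. Its symmetry and its evaluation in \cite[\S\S6.2--6.6]{FO2} are obtained by changes of variables, integration of additive characters over balls, and a telescoping sum. For $i=j=0$ these steps use only that $3$ and the coefficient are units.

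The result, \cite[Proposition 6.3]{FO2}, is the table above, with the integrals in the last line taken over $\abs c^2\le\abs a$. The shells with $\abs c^2>\abs a$ contribute zero, since the phase is not stationary on any of their residue classes.

\subsection{The metaplectic integral}
Vanishing outside $\O^2$ is clear. The entries of the table are real, so by \eqref{eq star} we may assume $\abs b\le\abs a\le1$. If $\abs a=\abs b=1$, both sides are $1$.

Suppose that $\abs a=1>\abs b$. By \eqref{eq kloos} we must show that
\[
\int_{\O^*}(b,ax)\,\psi\Bigl(\frac{x+a/x}b\Bigr)dx=\int_\O\psi\Bigl(\frac{3c-c^3/a}b\Bigr)dc.
\]
Cardano's substitution $w^3=ax$, $c=-w-a/w$ identifies the two phases. For $\abs b=q^{-1}$ it shows that the number of solutions of $3c-c^3/a=Y$ in the residue field is $1+\sum_{x+a/x=Y}(b,ax)$. This gives the formula, which is the identity of Duke and Iwaniec \cite{DI}. For $\abs b\le q^{-2}$ only the classes $x\equiv r$ and $c\equiv r$ with $r^2\equiv a\bmod\p$ contribute. The branch $w\equiv\rho r$ gives an isometry between them, and $(b,ax)=1$ there.

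Now let $a,b\in\p$. The integrand of \eqref{eq quadric} is supported where $(a,y,Q)$ and $(b,x,P)$ are primitive vectors. It is right $N(\O)$-invariant, and $f_N=1$ when $P,Q$ are units. We divide the domain into three pieces.

On the piece $\abs y=1$, the invariance lets us evaluate the integrand at a unit $Q$. With $w=y/P$, the piece contributes
\[
\abs{ab}^{-1}(a,b)\int_{\O^*}(a,y)\psi\Bigl(\frac{y+b/y}a\Bigr)dy\int_{\O^*}(w,b)\psi\Bigl(\frac{w+a/w}b\Bigr)dw.
\]
This vanishes unless $\abs a=\abs b=q^{-1}$. In that case it is a product of conjugate Gauss sums and equals $q$. The piece $\abs x=1$ gives the complex conjugate in the same way.

There remains the piece $x,y\in\p$, $P,Q\in\O^*$, on which $\kappa=(x/y,bQ/aP)(P,b)(Q,a)$. If $\abs a=q^{-1}$, it is empty unless $\abs b=\abs a$. Then $Q\equiv\nu P\bmod\p$, the integrand is $(PQ,a)$, and the integral is zero.

Let $\abs a\le q^{-2}$, and insert $\lambda$ as in \eqref{eq E}. We need the following formula. Let $\abs D=R^3$. If $R\ge q^2\abs b$, or if $R=q\abs b$ and the valuation of $b$ is prime to $3$, then
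\begin{equation}\label{eq HD}
\int_{\substack{z_1z_2z_3=D\\ \abs{z_i}=R}}(z_3/z_2,b)\,\psi\Bigl(\frac{z_1+z_2+z_3}b\Bigr)\frac{dz_2\,dz_3}{\abs{z_2z_3}}=\frac{\abs b}R\sum_{c^3=D}\psi(3c/b).
\end{equation}
In the second case this is the Hasse--Davenport product formula. In the first case only the classes $z_i/z_j\equiv1\bmod\p$ contribute, and on them the Morse lemma applies, because $(u-\rho v)(u-\rho^2v)$ is unimodular over $\O$.

On the shell $\abs x=\abs y=\abs\lambda=R$ we have $\kappa=(z_3/z_2,b)(z_3'/z_2',a)$. So when \eqref{eq HD} applies to both $a$ and $b$, \eqref{eq measure} gives
\begin{equation}\label{eq shell}
\int_{\text{shell}}\kappa\,\psi(E)=\abs{ab}\sum_\zeta\int_{\abs c=R}\psi\Bigl(\frac{3(a+\zeta b)c-c^3}{ab}\Bigr)dc.
\end{equation}
This remains true if the cubic terms are deleted from both sides.

The integral over $P$ vanishes if $\abs y\neq\abs\lambda$ and one of them is at least $q^2\abs b$. The integral over $Q$ vanishes if $\abs x\ne\abs\lambda$ and one of them is at least $q^2\abs a$. So the region $\max(\abs x,\abs y,\abs\lambda)\ge q^2\abs a$ reduces to shells. By \eqref{eq shell} it accounts for the range $\abs c\ge q^2\abs a$ in $\sum A_\zeta$; recall that $\abs c=1$ contributes zero. It remains to compare the region $\max(\abs x,\abs y,\abs\lambda)\le q\abs a$ with the range $\abs c\le q\abs a$.

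If $\abs b<\abs a$, then $\abs{xy}=\abs a$ on the quadric. For $\abs a\le q^{-3}$ the region is then empty, and the integrals over $c$ vanish because the linear term dominates. For $\abs a=q^{-2}$ only the shell $R=q^{-1}$ survives on either side, and \eqref{eq shell} applies to it.

If $\abs b=\abs a$, then at each point of the quadric in our region either $\abs{xy}<\abs a$ or $\abs x=\abs y$. So we may replace $\kappa$ by $(PQ,a)$. Without the cubic terms, \eqref{eq linear} shows that both sides equal $q\abs a^3$ if $\nu^3\equiv1\bmod\p$, and $0$ otherwise. The cubic terms matter only when $\abs a=q^{-2}$, and then only on the shell $R=q^{-1}$. There \eqref{eq shell} holds both with and without them. This proves Proposition~\ref{prop unit}.\qed

\section{Proof of the main theorem}\label{s:proof}

\subsection{The Bernstein center}
By Lemma~\ref{lem center}, part (2) of Theorem~\ref{thm main} says that each $T_z$ commutes with left and right multiplication in $\B$. Every element of $\B$ is fixed by $T_e$ for some idempotent $e\in\ZZ_c$. So it is enough to prove that
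\begin{equation}\label{eq goal}
T_z\varphi=\beta(z)\varphi=\varphi\beta(z),\qquad z\in\ZZ_c,\ \varphi\in\B.
\end{equation}

By Proposition~\ref{prop global}, for any finite set of pairs $(z,\varphi)$ we can write
\begin{equation}\label{eq expand}
\tau(T_z\varphi)=\sum_i\chi_i(z)J_i(\varphi)
\end{equation}
with positive eigenfunctionals $J_i$. Positive functionals are Hermitian, so $\beta(z^*)=\beta(z)^*$. Thus $\tau(T_z\varphi)=\langle\varphi,\beta(z^*)\rangle$, and Lemma~\ref{lem isom} gives
\begin{equation}\label{eq beta}
\beta(z_1z_2)=T_{z_1}\beta(z_2),\qquad\text{hence}\qquad\tau(\beta(z_1z_2))=\tau(\beta(z_1)\beta(z_2)).
\end{equation}

Put $X=\beta(z^*z)-\beta(z)^*\beta(z)$. For $\varphi\in\B$ let $\varphi_i=\chi_i(z)\varphi-\beta(z)\varphi$. Expanding the product and using \eqref{eq expand}, we find
\[
\langle X\varphi,\varphi\rangle=\tau(X\varphi\varphi^*)=\sum_iJ_i(\varphi_i\varphi_i^*)\ge0.
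\]
On the other hand, if $X\in\B_m$, then $\langle X1_m,1_m\rangle=\tau(X)=0$ by \eqref{eq beta}. The Cauchy--Schwarz inequality for the form $\langle X\cdot,\cdot\rangle$ gives $\langle X1_m,X\rangle=0$, so $X=0$. Replacing $z$ by $z^*$ as well, we obtain
\begin{equation}\label{eq mult}
\beta(z)^*\beta(z)=\beta(z)\beta(z)^*=\beta(z^*z).
\end{equation}

Now fix $z\in\ZZ_c$ and $\varphi\in\B_m$. Choose an idempotent $e\in\ZZ_c$ with $ez=z$ and $T_e1_m=1_m$. By \eqref{eq mult}, $\beta(e)$ is a self-adjoint idempotent. The squared norm of $1_m-\beta(e)1_m$ is $\tau(1_m)-\tau(T_e1_m)=0$. Hence $\beta(e)\varphi=\varphi\beta(e)=\varphi$.

Let $J$ be a positive eigenfunctional with character $\chi$, and put $z_0=z-\chi(z)e$. Then $\chi(z_0)=0$, so \eqref{eq mult} and \eqref{eq beta} give
\[
J(\beta(z_0)\beta(z_0)^*)=J(\beta(z_0)^*\beta(z_0))=J(T_{z_0^*z_0}\beta(e))=0.
\]
By the Cauchy--Schwarz inequality, $J(\beta(z_0)\varphi)=J(\varphi\beta(z_0))=0$. That is,
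\[
J(\beta(z)\varphi)=J(\varphi\beta(z))=\chi(z)J(\varphi)=J(T_z\varphi).
\]
These functionals separate points, so \eqref{eq goal} follows. Define $\Sh(z)$ to be the element of $\ZZ'$ that acts by $T_z$. By faithfulness it is unique, and $\Sh$ is a homomorphism.

\subsection{The principal series}
Let $\I^0$ and $\J^0$ be defined like $\I$ and $\J$, with $\theta$ replaced by the trivial character. They factor through the Jacquet modules of $\omega$ and $L$. For $t\in T$ put
\[
\phi_t=\delta(t)^{-1/2}\omega(t)\phi,\qquad f_t=\delta(t)^{-3/2}L(\iota(t))f,\qquad(t\cdot\varphi)(a,b)=\delta(t)^{3/2}\varphi(a/t_3',\,bt_1').
\]
The first two induce the normalized actions of $t$ and $\iota(t)$ on the Jacquet modules. The formula for $\omega(t)$ and \eqref{eq iota} give $\I^0_{\phi_t}=t\cdot\I^0_\phi$ and $\J^0_{f_t}=t\cdot\J^0_f$. In the same way, $t^{-1}\cdot\I_{\phi_t}$ and $t^{-1}\cdot\J_{f_t}$ are the orbital integrals of $\phi$ and $f$ with $\theta$ conjugated by $t$, respectively by $t'$ in the left variable.

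It remains to deal with the right variable on $G'$, where the character stays equal to $\theta$. So let $\J^1$ be defined with the trivial character in $u_1$ and $\theta$ in $u_2$. Like $\J^0$, it factors through the Jacquet module of $L$ and satisfies $\J^1_{f_t}=t\cdot\J^1_f$. The orbits with $ab\ne0$ are closed. Hence, on a given compact subset of $F^*\times F^*$,
\begin{equation}\label{eq asympt}
t^{-1}\cdot\I_{\phi_t}=\I^0_\phi,\qquad t^{-1}\cdot\J_{f_t}=\J^1_f
\end{equation}
once $\abs{t_1/t_2}$ and $\abs{t_2/t_3}$ are small enough.

Given $\varphi\in C_c^\infty(F^*\times F^*)$, choose $\phi$ and $f$ supported where $ab\ne0$ with $\I^0_\phi=\J^1_f=\varphi$. By \eqref{eq asympt}, $\phi_t\leftrightarrow f_t$ for all such $t$. By part (2), $(z\phi)_t\leftrightarrow(\Sh(z)f)_t$, and \eqref{eq asympt} now gives $\I^0_{z\phi}=\J^1_{\Sh(z)f}$.

A Bernstein center acts on normalized Jacquet modules through its restriction to the principal series. Let $z_T$ and $\Sh(z)_{T'}$ be these restrictions. The elements $\gamma^*(a,b)$ represent $T'\gamma(1,1)$ modulo $\mu_3$, so the functions $\varphi$ form the genuine regular representation of $T'$, with $T$ acting through $\iota$. We have shown that $z_T$ and $\Sh(z)_{T'}$ agree on it. Hence they agree on each irreducible quotient $\chi'$. This is part (3).

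\subsection{The spherical Hecke algebras}
Let $p\ne3$ and let $h,h'$ be as in part (4). Choose $z\in\ZZ$ whose product with the unit of $\H$ is $h$. Then $z\phi_\circ=\omega(h)\phi_\circ$, and $\Sh(z)f_\circ=h'$ by part (3). Since $\phi_\circ\leftrightarrow f_\circ$ by Theorem~\ref{thm FO} and Proposition~\ref{prop unit}, part (4) follows from part (2). This completes the proof of Theorem~\ref{thm main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor mult}]
Let $e\in\ZZ$ be the idempotent of $\pi$. The $\pi$-component of the $\SL_2(F)$-coinvariants of $\omega$ is a direct sum of copies of $\pi$. Since $\pi$ has a unique Whittaker model, the number of copies is $\dim e\M=\dim\Sh(e)\B$. Now $\Sh(e)$ is the idempotent of a set of blocks of $G'$, and the representations that lift to $\pi$ are the generic irreducible representations in these blocks. A supercuspidal block $\{\pi'\}$ contributes $(\dim\pi'_{N,\theta})^2$ to $\dim\Sh(e)\B$. Any other block would make both sides infinite.
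\end{proof}

\begin{remark}
The representatives $\xi_1(a)$ and $\xi_2(a)$ of \cite{FO2} lie in the orbits of $\xi^*(0,r^2,r)$ with $r=3(\rho^2-1)/a$ and of $\xi^*(r^2,0,r)$ with $r=3(1-\rho)/a$. So \eqref{eq sing1} and \eqref{eq sing2} pair them with $\gamma_1(-\rho c_1)$ and $\gamma_2(-c_2)$, in the notation of \cite[Theorem 3.1(2)]{FO2}. Spherical functions do not see the factor $\rho$, nor the ordering of the isolated orbits in \eqref{eq sing3}; general test functions determine both. The sign that we find is opposite to the one printed in \cite{FO2}, and agrees with that of \cite{FO1} (see \cite[\S10]{FO2}). Our argument uses only part (1) of \cite[Theorem 3.1]{FO2}.
\end{remark}

\end{document}
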